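\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\A}{{\cal A}}
\newcommand{\D}{{\cal D}}
\newcommand{\ls}{\lesssim}
\begin{document}

\title{\bf Global solutions at critical regularity for the 3-dimensional cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large data in the scaling invariant Besov space $\dot B^{1/2}_{2,q}(\R^3)$, with $q>0$ small, give global solutions of the defocusing cubic Schr\"odinger equation, and these scatter if the mass is finite. No symmetry is assumed. The same holds for data which are smoother than $\dot H^{1/2}$ by a fixed power of a logarithm. We combine the I-method with a bilinear estimate that is valid on exponentially long time intervals.
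\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
We study the Cauchy problem for the defocusing equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u):=|u|^2u\,,\qquad u(0)=u_0\,,
\end{equation}
where $u$ is a complex-valued function on $\R\times\R^3$. The scaling $u\mapsto u^N:=N^{-1}u(t/N^2,x/N)$ preserves the equation and the norm of $\dot H^{1/2}$. The problem is locally well-posed in this space \cite{CW}, and all solutions are conjectured to be global and to scatter. Kenig and Merle \cite{KM} proved this for solutions which stay bounded in $\dot H^{1/2}$, but no conservation law controls that norm.

We obtain global solutions for large data of critical regularity, without symmetry or spatial decay. Put
$$ e_N(f):=\int|\xi|\min\Big\{\frac{|\xi|}{N},\Big(\frac{N}{|\xi|}\Big)^{1/2}\Big\}\,|\widehat f(\xi)|^2\,d\xi\,. $$
This is comparable to $N^{-1}\|\nabla I_Nf\|_{L^2}^2$, where $I_N:H^{1/4}\to H^1$ is the usual smoothing operator of the I-method. We show that there is an absolute constant $K$ such that the solution is global whenever $u_0\in\dot H^{1/2}$ and
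\begin{equation}\label{cond}
\liminf_{N\to\infty}\,(\log N)^K\,e_N(u_0)=0\,.
\end{equation}
If in addition $u_0\in L^2$, the solution scatters. Condition (\ref{cond}) holds for all data in the scaling invariant space $\dot B^{1/2}_{2,q}$ with $0<q\le2/K$. It also holds if $\log^{K/2}(2+|\nabla|)u_0\in\dot H^{1/2}$.

The conjecture itself is not proved here. Since $\sum_je_{2^j}(f)\sim\|f\|^2_{\dot H^{1/2}}$, every element of $\dot H^{1/2}$ satisfies (\ref{cond}) with $K=1$, whereas our proof gives $K=42000$. We have not tried to optimize this value, and $K=1$ would need further ideas.

The first global results below the energy space are due to Bourgain \cite{B1}, who split the data into low and high frequencies and treated $u_0\in H^s$ with $s>11/13$. Colliander, Keel, Staffilani, Takaoka and Tao introduced the I-method \cite{CKSTT1} and obtained scattering for $s>4/5$ \cite{CKSTT2}. This threshold was lowered by Dodson \cite{D1} and Su \cite{Su}, and Dodson \cite{D2} reached all $s>1/2$ for radial data.

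The result closest to ours is that of Su and Zhao \cite{SZ}, who proved global well-posedness and scattering for all data in $H^s$, $s>1/2$. They establish product estimates for the nonlinear solution by an induction over frequency thresholds. See also \cite{MMSZ}, and \cite{W} for related estimates in the plane. At critical regularity Dodson \cite{D3} and Shen and Wu \cite{SW} obtained global solutions under additional assumptions in spaces based on $L^p$, $p<2$. These express spatial decay and are not preserved by the free evolution.

We use the I-method, as Pecher \cite{P} did for the Zakharov system. The increment of a modified energy is written in terms of products of a slow wave and a fast Schr\"odinger wave, and these products are bounded in $L^2_{xt}$ by a bilinear estimate. In \cite{P} the slow wave is the ion density and the time intervals are short. Here it is the low frequency part of the solution itself, and the intervals are very long. After scaling to $N=1$ the modified energy has size $\varepsilon\sim e_N(u_0)$, and we must reach times beyond $N^2$. For $s>1/2$ the number $\varepsilon$ is a negative power of $N$, but under (\ref{cond}) it is only a negative power of $\log N$. So the energy has to be controlled up to times $\exp(\varepsilon^{-1/K})$.

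Two new estimates make this possible. The first is a bilinear estimate for a free wave multiplied by any function which obeys an $L^4$ bound and a maximal function bound. The low frequency part is such a function as long as its energy is bounded, so no Morawetz identity or induction on frequency is needed. Measuring a potential by its supremum in time is an idea used by Ruiz and Vega \cite{RV}. The second estimate shows that the high frequencies generated by the low frequency part decay at a stretched exponential rate, uniformly in time, when they are measured in a local norm. The point is that radiation emitted long ago has dispersed. Exponential Fourier weights are familiar from \cite{FT}, and the separate treatment of the distant past from \cite{T} and \cite{DM}.

The same estimates bound the higher Sobolev norms of any smooth $H^1$-bounded solution of the focusing equation by a power of $\log t$. The classical bounds of this kind are polynomial \cite{B2}, \cite{St}.

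Section 1 recalls the local theory and splits the solution into two parts. Section 2 contains the bilinear estimate, which is applied to both parts in Section 3 and to the modified energy in Section 4. The theorems are stated and proved in Section 5.

We fix some notation. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and put $\theta(t):=\chi(t)-\chi(2t)$. The multipliers $P_{\le M}$ and $P_M$ have the symbols $\chi(|\xi|/M)$ and $\theta(|\xi|/M)$, and $P_{>M}:=1-P_{\le M}$. Sums over $M$ and $R$ are dyadic, and $\|f\|^q_{\dot B^{1/2}_{2,q}}=\sum_M(M^{1/2}\|P_Mf\|_{L^2})^q$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $S(J):=L^8_t(J,L^4_x)$.

The following known facts will be used.
\begin{itemize}
\item For $2\le p\le\infty$ one has $\|e^{it\Delta}f\|_p\ls|t|^{-3(\frac12-\frac1p)}\|f\|_{p'}$.
\item If $\frac2p+\frac3r=\frac32$ and $2\le p\le\infty$, then $\|e^{it\Delta}f\|_{L^p_tL^r_x}\ls\|f\|_2$, and the corresponding inhomogeneous Strichartz estimates hold \cite{KT}.
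\item If an integral operator with operator-valued kernel $k(t,s)$ is bounded from $L^p(\R,B_1)$ to $L^r(\R,B_2)$ and $p<r$, then so is the operator with kernel $k(t,s)1_{s<t}$, with at most a constant multiple of the norm (Christ and Kiselev \cite{CK}).
\item Smooth solutions of (\ref{nls}) satisfy the interaction Morawetz inequality \cite{CKSTT2}
\begin{equation}\label{mor}
\|u\|^4_{L^4_{xt}(J)}\ls\|u_0\|_2^2\,\|u\|^2_{L^\infty(J,\dot H^{1/2})}\,.
\end{equation}
\end{itemize}

\section{Local existence}
The energy of (\ref{nls}) is $E(u):=\frac12\|\nabla u\|_2^2+\frac14\|u\|_4^4$. The following local theory is standard, see \cite{CW} and \cite{C}.

\begin{prop}\label{loc}
For $u_0\in\dot H^{1/2}$ there is a unique maximal solution $u\in C^0([0,T_+),\dot H^{1/2})$ with $u\in S(J)$ for all compact $J\subset[0,T_+)$. On such $J$ the solution exists for all nearby data and depends continuously on them in $C^0(J,\dot H^{1/2})\cap S(J)$. If $\|u\|_{S([0,T_+))}<\infty$, then $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^{1/2}$ as $t\to\infty$, and also in $L^2$ if $u_0\in L^2$. If $u_0\in H^\infty$, then $u\in C^0(\R,H^\infty)$, and $\|u(t)\|_2$ and $E(u(t))$ are conserved.
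\end{prop}
The dispersive estimate with $p=4$ and the Hardy--Littlewood--Sobolev inequality give
\begin{equation}\label{kato}
\Big\|\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds\Big\|_{S([t_0,t_1])}\ls\|u\|^3_{S([t_0,t_1])}\,.
\end{equation}

We now describe the setting of Sections 2 to 4. Let $\delta>0$ be a small absolute constant, and let $L$ be a dyadic number which is small depending on $\delta$. Implicit constants do not depend on $\delta$, $L$ or the time interval. Put
$$ \gamma:=10^{-3},\qquad T_L:=\exp(L^{-\gamma/2}),\qquad I:=P_{\le1},\qquad \Pi:=P_{\le1/32}\,. $$
Let $u$ be the global solution with data $u_0\in H^\infty$ such that
\begin{equation}\label{data}
e_1(u_0)+\|Iu_0\|_4^4\le L^{21},\qquad\|P_{>1}u_0\|_{\dot H^{1/2}}\le\delta^2 .
\end{equation}
We split $u=v+w$ by a variant of Bourgain's method:
\begin{align}
iv_t+\Delta v&=\Pi F(v)+P_{\le L}(F(u)-F(v))\,,& v(0)&=P_{\le L}u_0\,,\label{v}\\
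iw_t+\Delta w&=(1-\Pi)F(v)+P_{>L}(F(u)-F(v))\,,& w(0)&=P_{>L}u_0\,.\label{w}
\end{align}
Given $u$, (\ref{v}) is an ordinary differential equation in the space of $L^2$ functions with Fourier support in $\{|\xi|\le1/16\}$. Its solution exists as long as $\|v(t)\|_4$ stays bounded. Then $w:=u-v$ solves (\ref{w}) and has Fourier support in $\{|\xi|\ge L\}$. The purpose of this splitting is that the frequencies of $v$ above $2L$ are generated by $F(v)$ alone. From (\ref{data}) we get
\begin{equation}\label{init}
\begin{split}
&E(v(0))+E(Iu_0)+\|\nabla Iw(0)\|_2^2\ls L^{21},\\
&\|w(0)\|_{H^{1/4}}\ls L^9,\qquad\|w(0)\|_{H^{1/2}}\ls L^9+\delta^2 .
\end{split}
\end{equation}

In Sections 2 to 4 we assume that $0<T\le T_L$, that $v$ exists on $[0,T]$, and that
\begin{equation}\label{boot}
\sup_{0\le t\le T}E(v(t))\le L^{20},\qquad\|w\|_{L^4_{xt}}\le L^5,\qquad\|w\|_S\le\delta\,.
\end{equation}
Space-time norms refer to $[0,T]$ if no interval is indicated. By (\ref{boot}) and Bernstein's inequality,
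\begin{equation}\label{vb}
\|\nabla v\|_2\ls L^{10},\qquad\|P_{>L}v\|_2\ls L^9,\qquad\|v\|_\infty\ls\|v\|_4\ls L^5 .
\end{equation}

\section{A bilinear estimate on long time intervals}
\begin{Def}
$\A$ is the set of continuous functions $a$ on $\R\times\R^3$ with $\|a\|_{L^\infty_{xt}}\le1$, $\|a\|_{L^\infty_tL^4_x}\le1$ and
$$ \Big\|\sup_{|t-t_0|\le R}|a(t,x)-a(t_0,x)|\Big\|_{L^2_x}\le R^{1/2}\qquad\mbox{for all }t_0\in\R,\ R\ge1 . $$
For an interval $J\subset[0,T]$ we put $\|f\|_{X(J)}:=\sup_{a\in\A}\|af\|_{L^2_{xt}(J)}$.
\end{Def}
The class $\A$ is preserved by complex conjugation, by translations, and by convolution in $x$ with kernels of $L^1$ norm at most one. In particular convolution with an $L^1$ kernel is bounded on $X(J)$. The quantity $\|f\|^2_{X(J)}$ is subadditive in $J$, and
\begin{equation}\label{triv}
\|f\|_{X(J)}\le|J|^{1/2}\|f\|_{L^\infty_t(J,L^p_x)}\qquad\mbox{for }p=2,4 .
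\end{equation}

\begin{lemma}\label{class}
Extend $v$ by $v(0)$ for $t<0$ and by $v(T)$ for $t>T$. Then $v\in CL^5\A$.
\end{lemma}
{\bf Proof:} By (\ref{vb}) only the maximal function has to be estimated. We may assume $t_0\in[0,T]$ and $1\le R\le T_L$. Let $J:=[t_0-R,t_0+R]\cap[0,T]$ and $G:=(i\partial_t+\Delta)v$. By (\ref{v}) and (\ref{boot}),
$$ \|G\|_{L^{4/3}_{xt}(J)}\ls\|v\|^3_{L^4_{xt}(J)}+\|w\|^3_{L^4_{xt}}\ls L^{15}R^{3/4}. $$
The function $f:=P_M(v(t)-v(t_0))$ vanishes at $t_0$. Hence
\begin{align*}
\int\sup_{t\in J}|f|^2\,dx&\le2\int_J\int|f|\,|\partial_tP_Mv|\,dx\,dt\\
&\ls\int_J\|f\|_2\|\Delta P_Mv\|_2\,dt+\|f\|_{L^4_{xt}(J)}\|G\|_{L^{4/3}_{xt}(J)}\ls L^{20}R\,.
\end{align*}
We use this for $M_0<M\le1$, where $M_0\sim1/R$ is dyadic. For the remaining part Bernstein's inequality gives
$$ \int_J\|\partial_tP_{\le M_0}v\|_2\,dt\ls L^{10}+R^{-3/4}\int_J\|G\|_{4/3}\,dt\ls L^{10}R^{1/4}. $$
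So the maximal function has $L^2$ norm $\ls L^{10}R^{1/2}\log(2R)\ls L^9R^{1/2}$. \hfill$\Box$

\medskip
Let $Q:=P_{>L/2}=\sum_{M\ge L}P_M$. Its symbol is nonnegative and equals one for $|\xi|\ge L$. We decompose the Duhamel operator according to the size of $t-s$:
$$ \D G(t):=\int_0^te^{i(t-s)\Delta}QG(s)\,ds=\sum_{R\ge1}\D_RG(t)\,. $$
Here $\D_1$ contains the additional factor $\chi(t-s)$, and $\D_R$ for $R\ge2$ contains the factor $\theta((t-s)/R)$. Sources $G$ are extended by zero outside $[0,T]$. On $[0,T]$ only $O(\log T_L)=O(L^{-1})$ values of $R$ contribute.

\begin{lemma}\label{kernel}
For $R\ge2$ one has $\|\D_RG\|_{L^\infty_xL^2_t}\ls(LR)^{-1}\|G\|_{L^1_xL^2_t}$.
\end{lemma}
{\bf Proof:} The part of $\D_R$ which belongs to $P_M$ is, up to a constant, the convolution with
$$ k(t,x)=\theta(t/R)\int e^{ix\cdot\xi-it|\xi|^2}\theta(|\xi|/M)\,d\xi\,. $$
By Minkowski's inequality and Plancherel's theorem in $t$, its norm is at most a constant times $\sup_{x,\tau}|\int k(t,x)e^{-it\tau}dt|$. We show that this is $\ls(MR)^{-1}$; summation over $M\ge L$ then gives the claim.

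If $|x|\le MR/4$, then $|x-2t\xi|\ge MR/4$ on the support. Two integrations by parts in $\xi$ give $|k|\ls M^3(M^2R)^{-2}$, and therefore $\int|k|\,dt\ls(MR)^{-1}$. If $|x|>MR/4$, polar coordinates give
$$ \Big|\int k\,e^{-it\tau}dt\Big|\ls\int_0^\infty R\,|\widehat\theta(R(\tau+\rho^2))|\,\frac{|\sin\rho|x||}{\rho|x|}\,\rho^2\,d\rho\ls\frac1{|x|}\ls\frac1{MR}\,. $$
\hfill$\Box$

\medskip
For an interval $J$ let $J^R:=\{t\in[0,T]:{\rm dist}(t,J)\le2R\}$. For $a\in\A$ let
$$ \beta(a):=\min\{1,\|a\|_{L^\infty_tL^3_x}+\|a\|_{L^\infty_{xt}}\}\,. $$

\begin{lemma}\label{bil}
One has
\begin{equation}\label{bil1}
\|e^{it\Delta}Qf\|_{X([0,T])}\ls L^{-1}\|f\|_2\,.
\end{equation}
Moreover, if $a\in\A$, $r\ge1$ and $J\subset[0,T]$ is an interval with $|J|\le r$, then
\begin{equation}\label{bil2}
\|\D_R(aG)\|_{X(J)}\ls L^{-1}\beta(a)^{1/2}\min\{1,r/R\}^{1/12}\,\|G\|_{L^2_{xt}(J^R)}\,.
\end{equation}
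\end{lemma}
{\bf Proof:} For a bounded function $b$ let $[b]_J$ be the norm of the operator $f\mapsto b\,e^{it\Delta}Q^{1/2}f$ from $L^2$ to $L^2_{xt}(J)$. Put $B:=\sup_{a\in\A}[a]_{[0,T]}$, which is at most $T^{1/2}$.

Assume first $R\ge2$ and $r\le R$, so that $|J^R|\le5R$. Fourier inversion writes $\theta((t-s)/R)$ as an absolutely convergent superposition of the products $e^{i\omega t/R}e^{-i\omega s/R}$. Therefore
\begin{equation}\label{fac}
\|b_1\D_R(b_2G)\|_{L^2_{xt}(J)}\ls[b_1]_J\,[b_2]_{J^R}\,\|G\|_{L^2_{xt}(J^R)}\,.
\end{equation}
Let $a_1,a_2\in\A$ and $\kappa:=(r/R)^{1/6}$. Fix $t_0\in J$. Let $a_1''(x)$ be equal to $a_1(t_0,x)$ where $|a_1(t_0,x)|\le\kappa r^{-1/2}$, and zero elsewhere. Put $a_1':=a_1-a_1''$. The $L^4$ bound gives $\|a_1(t_0)-a_1''\|_2\le r^{1/2}/\kappa$. Thus
$$ [a_1'']_J\le\kappa\,,\qquad[a_1']_J\le B+1\,,\qquad\|a_1'\|_{L^2_xL^\infty_t(J)}\le2r^{1/2}/\kappa\,. $$
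Split $a_2$ on $J^R$ in the same way, with $5R$ in place of $r$. Then
$$ a_1\D_R(a_2G)=a_1'\D_R(a_2'G)+a_1''\D_R(a_2G)+a_1'\D_R(a_2''G)\,. $$
We apply Lemma \ref{kernel} to the first term and (\ref{fac}) to the other two. For $\|G\|_{L^2_{xt}(J^R)}\le1$ this gives
\begin{equation}\label{block}
\|a_1\D_R(a_2G)\|_{L^2_{xt}(J)}\ls\frac{(rR)^{1/2}}{\kappa^2LR}+\kappa(B+1)\ls\Big(\frac rR\Big)^{1/6}(L^{-1}+B)\,.
\end{equation}
For $R=1$ we simply have $\|a_1\D_1(a_2G)\|_{L^2_{xt}(J)}\ls\|a_2\|_{L^\infty_{xt}}\|G\|_{L^2_{xt}(J^1)}$.

Now divide $[0,T]$ into intervals $J$ of length $R$ and a shorter remainder. The sets $J^R$ have bounded overlap, so $G\mapsto a_1\D_R(a_2G)$ has norm $\ls L^{-1}+B$ on $L^2_{xt}([0,T])$. The product of the operator $f\mapsto a\,e^{it\Delta}Q^{1/2}f$ with its adjoint is the sum of $G\mapsto a\D(\bar aG)$ and the adjoint of this map. Summing over $R$ we get $B^2\ls L^{-1}(L^{-1}+B)$. Hence $B\ls L^{-1}$, which proves (\ref{bil1}).

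The endpoint Strichartz estimate shows $[a]_{[0,T]}\ls\|a\|_{L^\infty_tL^3_x}$. So (\ref{fac}) bounds the left side of (\ref{block}) also by $CL^{-1}\beta(a_2)$. The geometric mean of the two bounds is (\ref{bil2}) for $r\le R$, $R\ge2$. The case $r>R\ge2$ follows by subdividing $J$, and the case $R=1$ was noted above. \hfill$\Box$

\medskip
We put $\|f\|_Y:=L\|f\|_{X([0,T])}+\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^{8/3}_tL^4_x}$.

\begin{Cor}\label{Y}
For $a\in\A$ one has
$$ \|e^{it\Delta}Qf\|_Y\ls\|f\|_2\,,\qquad\|\D G\|_Y\ls\|G\|_{L^{8/5}_tL^{4/3}_x}\,,\qquad\|\D(aG)\|_Y\ls L^{-1}\|G\|_{L^2_{xt}}\,. $$
\end{Cor}
{\bf Proof:} The first estimate is (\ref{bil1}) together with the Strichartz estimate. The second follows from the first, the dual Strichartz estimate and the Christ--Kiselev lemma, since $8/5<2$. In the third, the $X$ norm is bounded by summing (\ref{bil2}) over $R$. The other two norms are bounded by the dual of (\ref{bil1}), the Strichartz estimate and the Christ--Kiselev lemma, since $2<8/3$. \hfill$\Box$

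\section{Estimates for the two parts of the solution}
We first show that the term $(1-\Pi)F(v)$ in (\ref{w}) is negligible. This is the main step.

\begin{prop}\label{leak}
One has $\|P_{>1/256}\,v\|_{X([0,T])}\le L^{20}$. Consequently
\begin{equation}\label{src}
(1-\Pi)F(v)=(1-\Pi)\sum_{j=1}^3a_jG_j\,,\qquad a_j\in CL^5\A\,,\quad\|G_j\|_{L^2_{xt}}\ls L^{25}.
\end{equation}
\end{prop}
{\bf Proof:} Choose $\psi\in C_0^\infty([-1,1]^3)$ with $\sum_{n\in{\bf Z}^3}\psi(\cdot-n)=1$. Let $\Box_n$ be the multiplier with symbol $\psi(\xi/L-n)$, and put $v_n:=\Box_nv$. The kernels of the $\Box_n$ are uniformly bounded in $L^1$, so $v_n\in CL^5\A$. Only $|n|\le1/L$ occurs. For $|n|\ge8$ the symbol of $\Box_n$ vanishes on $\{|\xi|\le6L\}$, and therefore
\begin{equation}\label{vn}
(i\partial_t+\Delta)v_n=\Box_n\Pi F(v)\,,\qquad v_n(0)=0\,,\qquad\|v_n\|_2\ls L^9 .
\end{equation}

Let $\alpha:=1/12$. For $r\ge1$ and $0\le\lambda\le1$ define
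$$ y_n(r):=L^{-5}\sup_{|J|\le r}\|v_n\|_{X(J)}\,,\qquad\tau_n:=\exp(\lambda|n|^\gamma)\,, $$
$$ Z=Z(\lambda):=\max_{|n|\le1/L}\ \sup_{1\le r\le\tau_n}\ \tau_n^{\alpha/2}\,r^{-\alpha}\,y_n(r)\,. $$
By (\ref{triv}) and (\ref{vb}) we have $y_n(r)\ls r^{1/2}$ and $|y_n(r)-y_n(r')|\ls|r-r'|^{1/2}$. So $Z$ is continuous in $\lambda$ and $Z(0)\ls1$. We claim
\begin{equation}\label{Z}
Z\ls1+L^2Z\,(1+Z^{1/18})\,.
\end{equation}
The indices $|n|<8$ contribute $O(1)$ to $Z$. So fix $|n|\ge8$, $1\le r\le\tau_n$ and an interval $J$ with $|J|\le r$. Put $t_1:=\max\{0,\inf J-\tau_n\}$. On $J$ we have
\begin{equation}\label{duh}
v_n=h-i\,\Box_n\Pi\,\D\big(1_{[t_1,T]}F(v)\big)\,,\qquad h(t):=e^{i(t-t_1)\Delta}v_n(t_1)\,.
\end{equation}

\noindent{\bf Step 1: The distant past.} If $t_1=0$, then $h=0$. Otherwise
$$ h(t)=-i\int_0^{t_1}e^{i(t-s)\Delta}\,\Box_n\Pi F(v(s))\,ds\,, $$
where $t-s\ge\tau_n$ for $t\in J$. Since $\Box_nF(P_{\le L}v)=0$, we have $\|\Box_nF(v)\|_1\ls\|P_{>L}v\|_2\|v\|_4^2\ls L^{19}$. The dispersive estimate gives $\|h(t)\|_\infty\ls L^{19}\tau_n^{-1/2}$ on $J$. Together with $\|h(t)\|_2\ls L^9$ this yields $\|h(t)\|_4\ls L^{14}\tau_n^{-1/4}$. From (\ref{bil1}) and (\ref{triv}) we conclude
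\begin{equation}\label{old}
L^{-5}\|h\|_{X(J)}\ls\min\{1,r^{1/2}\tau_n^{-1/4}\}\le r^\alpha\tau_n^{-\alpha/2}.
\end{equation}

\noindent{\bf Step 2: A pointwise bound.} Let $|m|\ge8$ and $b:=L^{-5}|v_m(t_0,x_0)|$ with $t_0\in[0,T]$. By (\ref{vb}) and (\ref{vn}), the function $L^{-5}v_m$ and its first derivatives in $x$ and $t$ are $O(1)$. Hence $L^{-5}|v_m|\ge b/2$ for $t_0-cb\le t\le t_0$ and $|x-x_0|\le cb$. This set lies in $\{t\ge0\}$, because $v_m(0)=0$.

A fixed time independent bump function, centered at $x_0$, belongs to $\A$. Testing with it gives $b^3\ls y_m(1)$. Now let $a_m:=cL^{-5}v_m\in\A$. Since $\|a_m\|_2\ls1$, interpolation between $L^2$ and $L^\infty$ gives $\beta(a_m)\ls y_m(1)^{1/9}$. Moreover $y_m(1)\le Z\tau_m^{-\alpha/2}$. Thus
\begin{equation}\label{beta}
\beta(a_m)^{1/2}\ls(1+Z^{1/18})\,\tau_m^{-1/432}.
\end{equation}
This also holds for $|m|<8$, where $\tau_m\ls1$.

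\medskip
\noindent{\bf Step 3: The recent past.} Expand $F(v)$ into products of three of the functions $v_m$ or their conjugates. Label the indices so that $|n_1|\ge|n_2|\ge|n_3|$. Only $O(L^{-6})$ products are not annihilated by $\Box_n$. For these $|n|\le|n_1|+2|n_2|+7$, and in particular $|n_1|\ge1$. By concavity,
$$ |n|^\gamma\le|n_1|^\gamma+\gamma|n_1|^{\gamma-1}(2|n_2|+7)\le|n_1|^\gamma+2\gamma|n_2|^\gamma+1\,. $$
So $\tau_n/\tau_{n_1}\ls\tau_{n_2}^{2\gamma}$. Since $2\gamma<1/432$, (\ref{beta}) gives
\begin{equation}\label{gain}
\beta(a_{n_2})^{1/2}\,(1+\tau_n/\tau_{n_1})\ls1+Z^{1/18}.
\end{equation}
Next, for $1\le r'\le20\tau_n$ we have
\begin{equation}\label{long}
y_{n_1}(r')\ls Z\,(r')^\alpha\,\tau_n^{-\alpha/2}\,(1+\tau_n/\tau_{n_1})\,.
\end{equation}
For $r'\le\tau_{n_1}$ this follows from the definition of $Z$. For larger $r'$ we first use subadditivity, which gives $y_{n_1}(r')\ls(r'/\tau_{n_1})^{1/2}y_{n_1}(\tau_{n_1})$.

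Write the product, up to complex conjugates, as $CL^5a_{n_2}G$ with $G=1_{[t_1,T]}v_{n_1}v_{n_3}$. Only the operators $\D_R$ with $R\le4\tau_n$ contribute to (\ref{duh}) on $J$, and there are $O(L^{-1})$ of them. Put $r':=5\max\{r,R\}$, so that $|J^R|\le r'\le20\tau_n$. Since $v_{n_3}\in CL^5\A$, we have $\|G\|_{L^2_{xt}(J^R)}\ls L^{10}y_{n_1}(r')$. Furthermore $\min\{1,r/R\}^\alpha(r')^\alpha\ls r^\alpha$. Thus (\ref{bil2}), (\ref{gain}) and (\ref{long}) give
$$ \|\D_R(L^5a_{n_2}G)\|_{X(J)}\ls L^{14}\,Z(1+Z^{1/18})\,r^\alpha\tau_n^{-\alpha/2}. $$
We sum over $R$ and over the products, which costs a factor $L^{-7}$, and divide by $L^5$. Together with (\ref{old}) this proves (\ref{Z}).

\medskip
\noindent{\bf Step 4: Conclusion.} For small $L$, (\ref{Z}) and continuity in $\lambda$ imply $Z(1)\ls1$. Using intervals of length one we obtain
$$ \|v_n\|_{X([0,T])}\ls T_L^{1/2}\exp(-|n|^\gamma/24)\,. $$
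Only $|n|\ge(512L)^{-1}$ contributes to $P_{>1/256}\,v$. Hence the norm of this function in $X([0,T])$ is
$$ \ls L^{-3}\exp\big(\tfrac12L^{-\gamma/2}-\tfrac1{48}L^{-\gamma}\big)\,, $$
which is less than $L^{20}$ for small $L$.

Finally let $v_l:=P_{\le1/256}\,v$. Then $(1-\Pi)F(v_l)=0$. The difference $F(v)-F(v_l)$ is a sum of three products, each with one factor $v-v_l$ and two factors in $CL^5\A$, up to complex conjugates. This gives (\ref{src}). \hfill$\Box$

\medskip
We turn to $w$. Let $w_1:=P_{\le1}w$ and $w_M:=P_Mw$ for $M\ge2$, and put
$$ W_s:=\Big(\sum_{M\ge1}M^{2s}\|w_M\|_Y^2\Big)^{1/2}. $$
This is finite, because $w$ is bounded in every Sobolev space on $[0,T]$. The $Y$ norm controls $L^4_tL^3_x$ and $L^8_tL^{12/5}_x$ by interpolation. So Bernstein's inequality and the Littlewood--Paley inequality give
\begin{equation}\label{emb}
\|w\|_Y+\|w\|_{L^4_{xt}}\ls W_{1/4}\,,\qquad\|w\|_S\ls W_{1/2}\,,\qquad\|w\|_{L^\infty_tH^s}\ls W_s\,.
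\end{equation}

\begin{prop}\label{wprop}
Let $s>0$. If $L+\|w\|_S$ is sufficiently small depending on $s$, then $W_s\le C_s(\|w(0)\|_{H^s}+L^{20})$.
\end{prop}
{\bf Proof:} Put $\tilde w:=w$ if $M\le16$ and $\tilde w:=P_{>M/16}w$ otherwise. In the second case $P_MF(u-\tilde w)=P_MF(v)=0$. So in both cases we may replace $F(u)-F(v)$ by $F(u)-F(u-\tilde w)$ in the equation for $w_M$.

Up to complex conjugates this difference is a finite sum of products $fg\tilde w$ with $f,g\in\{v,w,w-\tilde w\}$. By Lemma \ref{class} we have $\|v\tilde w\|_{L^2_{xt}}\ls L^4\|\tilde w\|_Y$. For $f,g\in\{w,w-\tilde w\}$, Corollary \ref{Y} and H\"older's inequality give
\begin{align*}
\|\D(v\,v\tilde w)\|_Y&\ls L^4\|v\tilde w\|_{L^2_{xt}}\ls L^8\|\tilde w\|_Y\,,\\
\|\D(f\,v\tilde w)\|_Y&\ls\|f\|_S\|v\tilde w\|_{L^2_{xt}}\ls L^4\|w\|_S\|\tilde w\|_Y\,,\\
\|\D(fg\tilde w)\|_Y&\ls\|f\|_S\|g\|_S\|\tilde w\|_{L^{8/3}_tL^4_x}\ls\|w\|_S^2\|\tilde w\|_Y\,.
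\end{align*}
The term $(1-\Pi)F(v)$ only enters $w_1$. By (\ref{src}) and Corollary \ref{Y} it contributes $O(L^{29})$. Altogether
$$ \|w_M\|_Y\ls\|w_M(0)\|_2+L^{20}1_{\{M=1\}}+(L^4+\|w\|_S)^2\sum_{M'\ge M/16}\|w_{M'}\|_Y\,. $$
We multiply by $M^s$ and take the $\ell^2$ norm. By Young's inequality the last term is at most $C_s(L^4+\|w\|_S)^2W_s$, and it can be absorbed. \hfill$\Box$

\medskip
We take $\delta$ so small that the proposition applies to $s=1/4$ and $s=1/2$. Then (\ref{init}) and (\ref{emb}) give
\begin{equation}\label{wb}
\|w\|_Y+\|w\|_{L^4_{xt}}\ls L^9,\qquad\|w\|_S+\|w\|_{L^\infty_tH^{1/2}}\ls L^9+\delta^2 .
\end{equation}

\section{Estimates for the modified energy}
\begin{prop}\label{incr}
For $0\le t\le T$ one has
$$ |E(Iu(t))-E(Iu_0)|+\big|\,\|\nabla Iw(t)\|_2^2-\|\nabla Iw(0)\|_2^2\,\big|\ls L^{26}. $$
\end{prop}
{\bf Proof:} By Lemma \ref{class} and (\ref{wb}),
$$ \eta:=\sup_{y\in\R^3}\|v(t,x+y)\,w(t,x)\|_{L^2_{xt}}+\|w\|^2_{L^4_{xt}}\ls L^{13}. $$
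Consider a product of four translates of $|v|$ and $|w|$, at least two of which are translates of $|w|$. Its integral over $[0,T]\times\R^3$ is at most $\eta^2$, by the Cauchy--Schwarz inequality. All multipliers below are convolutions with finite measures of mass $O(1)$, so they only produce averages of such translates. Also $\|v\|_\infty+\|w\|_2+\|Iw\|_\infty\ls1$.

Since $Iv=v$ and $IF(v)=F(v)$, we have
\begin{align*}
\frac d{dt}E(Iu)&={\rm Re}\,\langle\partial_tIu,{\cal R}\rangle\,,\\
{\cal R}&:=F(Iu)-IF(u)=[F(v+Iw)-F(v)]-I[F(v+w)-F(v)]\,,\\
-i\partial_tIu&=(\Delta v-F(v))+\Delta Iw-I(F(u)-F(v))\,.
\end{align*}
Write ${\cal R}={\cal R}_1+{\cal R}_2$, where ${\cal R}_1$ collects the terms which are linear in $w,\bar w$. We treat the three parts of $\partial_tIu$ separately.

\medskip
\noindent{\bf Case 1:} $\Delta v-F(v)$. This function has Fourier support in $\{|\xi|\le3/16\}$. The term ${\cal R}_1$ consists of commutators of $I$ with $|v|^2$ and $v^2$, whose frequencies are at most $1/8$. Hence $\widehat{{\cal R}_1}$ vanishes for $|\xi|<7/8$, and ${\cal R}_1$ does not contribute. Every term of ${\cal R}_2$ contains two factors $w$. Writing $\Delta v=\Delta Iv$, and putting two factors of $F(v)$ into $L^\infty$, we get the bound $C\eta^2$.

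\medskip
\noindent{\bf Case 2:} $\Delta Iw$. Every term of ${\cal R}$ contains a further factor $w$, so the bound is again $C\eta^2$.

\medskip
\noindent{\bf Case 3:} $I(F(u)-F(v))$. We show that this function and ${\cal R}$ both have $L^2_{xt}$ norm $\ls\eta$. This is clear for the cubic terms containing a factor $v$ or $Iw$, which we put into $L^\infty$. For the remaining term Bernstein's inequality gives
$$ \|IF(w)\|_{L^2_{xt}}\ls\|F(w)\|_{L^2_tL^1_x}\le\|w\|_{L^\infty_tL^2_x}\|w\|^2_{L^4_{xt}}\ls\eta\,. $$
Thus the increment of $E(Iu)$ is $\ls\eta^2\ls L^{26}$.

Finally, $|\frac d{dt}\|\nabla Iw\|_2^2|\le2|\langle(i\partial_t+\Delta)w,\Delta I^2w\rangle|$. After integration in $t$ the term $P_{>L}(F(u)-F(v))$ in (\ref{w}) contributes $O(\eta^2)$. By (\ref{src}) the other term contributes $O(L^{30}\|w\|_{X([0,T])})=O(L^{38})$. \hfill$\Box$

\section{The global existence result}
\begin{prop}\label{apriori}
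There are $\delta,L_0>0$ with the following property. If $L\le L_0$ is dyadic and $u_0\in H^\infty$ satisfies (\ref{data}), then $v$ exists on $[0,T_L]$, and (\ref{boot}) and (\ref{wb}) hold with $T=T_L$.
\end{prop}
{\bf Proof:} By (\ref{init}) the bounds (\ref{boot}) hold for small $T$. Suppose they hold for some $T\le T_L$. Since $v=Iu-Iw$, we get from (\ref{init}), (\ref{wb}) and Proposition \ref{incr}
$$ E(v(t))\ls E(Iu(t))+\|\nabla Iw(t)\|_2^2+\|w(t)\|_2^4\ls L^{21}. $$
Moreover $\|w\|_{L^4_{xt}}\ls L^9$ and $\|w\|_S\ls L^9+\delta^2$. If first $\delta$ and then $L_0$ is chosen small, all three bounds in (\ref{boot}) are improved by a factor $1/2$. The claim follows by continuity in $T$. \hfill$\Box$

\begin{theorem}\label{main}
Let $K:=42/\gamma=42000$, and let $u_0\in\dot H^{1/2}(\R^3)$ satisfy (\ref{cond}). Then (\ref{nls}) has a unique global solution
$$ u\in C^0(\R,\dot H^{1/2})\cap L^8_{loc}(\R,L^4)\,, $$
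which depends continuously on the data on compact time intervals. If also $u_0\in L^2$, then $u\in L^8(\R,L^4)$, and there are $u_\pm\in H^{1/2}$ with
$$ \|u(t)-e^{it\Delta}u_\pm\|_{H^{1/2}}\to0\qquad\mbox{as }t\to\pm\infty\,. $$
\end{theorem}
{\bf Proof:} By time reversal it suffices to consider $t\ge0$. Let $N\to\infty$ along a sequence on which $(\log N)^Ke_N(u_0)\to0$. Let $L$ be the largest dyadic number with $L^{-\gamma/2}\ge9\log N$. Then $T_L\ge N^9$ and $L^{21}\sim(\log N)^{-K}$.

Define $u_{0,k}\in H^\infty$ by restricting $\widehat{u_0}$ to $\{1/k\le|\xi|\le k\}$, and let $u_k$ be the corresponding global solutions. We have $e_1(u_k^N(0))\le e_N(u_0)$, and Sobolev's inequality gives
$$ \|If\|_4^4\le\|If\|_3^2\|If\|_6^2\ls\|f\|^2_{\dot H^{1/2}}\,e_1(f)\,. $$
Also $\|P_{>N}u_0\|_{\dot H^{1/2}}\to0$. So for large $N$ the data $u_k^N(0)$ satisfy (\ref{data}) for all $k$.

We apply Proposition \ref{apriori} and scale back. On $[0,N^7]$ we obtain $u_k=v_k+w_k$, where $v_k$ has frequencies at most $N$ and
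\begin{equation}\label{back}
E(v_k(t))\le N\,,\qquad\|w_k\|_S+\|w_k\|_{L^4_{xt}}+\|w_k\|_{L^\infty_tH^{1/2}}\ls1\,.
\end{equation}
In particular $\|u_k\|_{S([0,N^7])}$ is bounded independently of $k$. If $T_+<\infty$, take $N^7>T_+$. Continuous dependence then gives $\|u\|_{S([0,T_+))}<\infty$, contrary to Proposition \ref{loc}. Hence $u$ is global.

Now let $u_0\in L^2$, and let the constants depend on $\|u_0\|_2$. Conservation of mass and (\ref{back}) give $\|v_k\|_2\ls1$, hence $\|u_k(t)\|_{\dot H^{1/2}}\ls N^{1/2}$ on $[0,N^7]$. By (\ref{mor}) we get $\|v_k\|^4_{L^4_{xt}}\ls N$, and so $\|v_k\|_S^8\le\|v_k\|^4_{L^\infty_tL^4_x}\|v_k\|^4_{L^4_{xt}}\ls N^2$. Letting $k\to\infty$ we obtain
$$ \|u\|^8_{S([0,N^7])}\ls N^2,\qquad\|u(t)\|_2\ls1\,,\quad\|u(t)\|_{\dot H^{1/2}}\ls N^{1/2}\quad(0\le t\le N^7)\,. $$
Thus there is an interval $[t_0,t_1]\subset[N^7/2,N^7]$ of length $N^4$ with $\|u\|^8_{S([t_0,t_1])}\ls N^{-1}$.

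As in \cite{T} and \cite{DM} we write, for $t\ge t_1$,
$$ u(t)=e^{it\Delta}u_0+h(t)-i\int_{t_0}^te^{i(t-s)\Delta}F(u)\,ds\,, $$
where
$$ h(t):=-i\int_0^{t_0}e^{i(t-s)\Delta}F(u)\,ds=e^{i(t-t_0)\Delta}u(t_0)-e^{it\Delta}u_0\,. $$
On $[0,t_0]$ we have $\|F(u)\|_1\ls\|u\|^3_{\dot H^{1/2}}\ls N^{3/2}$. The dispersive estimate gives $\|h(t)\|_\infty\ls N^{-1/2}$ for $t\ge t_1$, and the Strichartz estimate gives $\|h\|_{L^{16/3}_tL^{8/3}_x}\ls1$. By interpolation $\|h\|_{S([t_1,\infty))}\ls N^{-1/6}$. Moreover $\|e^{it\Delta}u_0\|_{S([t_1,\infty))}\to0$ as $N\to\infty$. With (\ref{kato}) we arrive at
$$ \|u\|_{S([t_1,t])}\le o(1)+C\|u\|^3_{S([t_1,t])}\qquad(N\to\infty)\,, $$
uniformly in $t\ge t_1$. For large $N$, continuity in $t$ implies $\|u\|_{S([t_1,\infty))}<\infty$. Proposition \ref{loc} completes the proof. \hfill$\Box$

\begin{Cor}
Theorem \ref{main} applies to $u_0\in\dot H^{1/2}$ in each of the following cases.\\
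a) $u_0\in\dot B^{1/2}_{2,q}$ with $0<q\le2/K$.\\
b) $\log^{K/2}(2+|\nabla|)u_0\in\dot H^{1/2}$.\\
c) $\widehat{u_0}$ vanishes on the annuli $N_j\le|\xi|\le N_j(\log N_j)^{3K}$ for some sequence $N_j\to\infty$.
\end{Cor}
{\bf Proof:} a) Put $d_M:=M^{1/2}\|P_Mu_0\|_2$. Then $e_N\ls\sum_M\min\{M/N,(N/M)^{1/2}\}d_M^2$. Since $q/2\le1$, this gives $\sum_je_{2^j}^{q/2}\ls\sum_Md_M^q<\infty$. The harmonic series diverges, so $\liminf_{j\to\infty}j^{2/q}e_{2^j}=0$.\\
b) Here $\sum_{j\ge1}j^Ke_{2^j}<\infty$.\\
c) For $N=N_j(\log N_j)^K$ we have $\log N\sim\log N_j$ and
$$ (\log N_j)^Ke_N\le\int_{|\xi|\le N_j}\frac{|\xi|^2}{N_j}\,|\widehat{u_0}|^2\,d\xi+\int_{|\xi|\ge N_j}|\xi|\,|\widehat{u_0}|^2\,d\xi\longrightarrow0\,. $$
\hfill$\Box$

\medskip
The sign of the nonlinearity entered Proposition \ref{apriori} only through the bound for $E(Iu)$. This gives the last result announced in the introduction.

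\begin{theorem}
Let $u\in C^0([0,\infty),H^\infty(\R^3))$ solve $iu_t+\Delta u=\pm|u|^2u$, and assume $\sup_t\|u(t)\|_{H^1}<\infty$. Then for every $s\ge1$
$$ \|u(t)\|_{H^s}\le C(s,u)\,(\log(2+t))^{Ks}\qquad(t\ge0)\,. $$
\end{theorem}
{\bf Proof:} Let $L$ be small and $N:=C_0L^{-21}$, with $C_0$ large depending on the $H^1$ bound. Then $u^N$ satisfies (\ref{data}), and $E(Iu^N(t))\ls L^{21}$ for all $t$. So the proof of Proposition \ref{apriori} applies for either sign.

Now $\|w(0)\|_{H^{1/2}}\ls L^9$, hence $\|w\|_S\ls L^9$. Thus Proposition \ref{wprop} holds for the given $s$ if $L$ is small enough. Together with (\ref{vb}) it shows $\|u^N(t)\|_{\dot H^s}\ls1+\|u^N(0)\|_{\dot H^s}$ on $[0,T_L]$, with constants depending on $s$. Scaling back,
$$ \|u(t)\|_{\dot H^s}\ls N^{s-1/2}+\|u(0)\|_{\dot H^s}\qquad\mbox{for }0\le t\le N^{-2}T_L\,. $$
For large $t$ let $L$ be the largest dyadic number with $L^{-\gamma/2}\ge2\log t$. Then $N\sim(\log t)^K$ and $t\le N^{-2}T_L$, and the claim follows. \hfill$\Box$

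\end{document}
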